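# Bounded projections onto a von Neumann subalgebra

Claude

*Autonomous unpublished manuscript*

**Introduction.** Let $M\subset N$ be von Neumann algebras, and suppose that $M$ is complemented in $N$ as a Banach space. Must $M$ be the range of a projection of norm one? Pisier recorded this question in the 1993 version of [P3], where he gave a positive answer when the given projection is completely bounded (c.b.) and $M$ is semi-finite.

We show that the answer is always positive. There is no restriction on $M$, and $N$ may be any $C^*$-algebra. In particular, a von Neumann algebra which is complemented in $B(H)$ is injective. We deduce this from a stronger result: if $M$ is the range of a weak\* continuous projection on $N$, then it is the range of a normal conditional expectation.

For c.b. projections, the case $N=B(H)$ is due to Pisier [P4] and to Christensen and Sinclair [CS1]. General inclusions of arbitrary type are treated in [CS2]; see also [P5, Chapter 23] for Haagerup's approach. For bounded projections, the question was known to reduce to type $\mathrm{II}_1$. Positive answers were known for $N=B(H)$ when the projection is a bimodule map [BP], when $M\simeq M\bar\otimes M$ [P2], when $M\simeq M_n(M)$ for some $n\ge2$ or $M$ is a free group factor [HP], and when $M$ is a factor with nontrivial fundamental group [CW]. Christensen [C] settled the case of factors with property $\Gamma$. These arguments for general bounded projections use extra structure of $M$, which we will not need. The recent preprint [O] averages bounded maps from $M$ to itself into module maps; we do not use it.

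In the second part of the paper we weaken the hypothesis further when $M$ has a faithful normal tracial state $\tau$. A norm one projection exists as soon as the inclusion $M\to L_p(\tau)$ extends to a bounded map $N\to L_p(\tau)$ for some $p>2$. This range of $p$ is optimal, because for $p=2$ an extension always exists. We also obtain a Banach space characterization of the weak expectation property.

For general facts on von Neumann algebras see [KR, Ta], and for c.b. maps see [Pa]. A linear map between dual spaces is called *normal* if it is weak\* continuous. By Tomiyama's theorem [T], a norm one projection onto a $C^*$-subalgebra is a completely positive bimodule map. Von Neumann subalgebras are taken to contain the unit, which can be arranged by passing to a corner of $N$.

The following routine lemma allows us to work in corners.

**Lemma 0.1.** *Let $M\subset N$ be von Neumann algebras. Assume that every nonzero central projection of $M$ dominates a nonzero projection $p\in M$ for which there is a normal norm one projection from $pNp$ onto $pMp$. Then there is a normal norm one projection from $N$ onto $M$.*

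**Proof.** Take a maximal family $(p_\alpha)$ of such projections with mutually orthogonal central supports, and let $E_\alpha$ be the corresponding maps. Then $p=\sum p_\alpha$ has central support $1$, and $E(x)=\sum E_\alpha(p_\alpha xp_\alpha)$ is a normal norm one projection from $pNp$ onto $pMp$.

Choose partial isometries $(v_i)_{i\in I}$ in $M$ with $v_i^*v_i\le p$ and $\sum v_iv_i^*=1$, and let $V$ be the row $(v_i)$. For $x\in N$, the matrix $V^*xV$ lies in $pNp\bar\otimes B(\ell_2(I))$. The map
$$x\mapsto V\,(E\otimes \mathrm{id})(V^*xV)\,V^*$$
is a normal contraction from $N$ to $M$. It fixes $M$ because $VV^*=1$. ∎

## §1. Projections.

**Theorem 1.1.**

*(i) Let $N$ be a $C^*$-algebra, and let $M$ be a $C^*$-subalgebra which is isomorphic to a von Neumann algebra. If there is a bounded linear projection from $N$ onto $M$, then there is one of norm one.*

*(ii) Let $M\subset N$ be von Neumann algebras. If there is a normal linear projection from $N$ onto $M$, then there is a normal one of norm one.*

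We will prove (ii) and then obtain (i) by passing to biduals. The pieces are assembled at the end of the section.

Our main tool is the little Grothendieck inequality of Pisier [P1], in the form given by Haagerup [H2, Appendix]. If $S$ is a bounded linear map from a $C^*$-algebra $B$ to a Hilbert space, there are positive functionals $f,g$ on $B$, of norm at most one, such that
$$\|Sx\|^2\le \|S\|^2\big(f(x^*x)+g(xx^*)\big)\qquad (x\in B).\tag{1.1}$$
When $B$ is a von Neumann algebra and $S$ is normal, we may replace $f$ and $g$ by their normal parts. Indeed, (1.1) extends to $B^{**}$ by Kaplansky's theorem, and $Sx=S^{**}(zx)$, where $z$ is the central projection of $B^{**}$ supporting the normal functionals.

*Notation.* If $\tau$ is a faithful normal tracial state on $M$, we view $M$ as a subspace of $L_2(\tau)$, whose norm is denoted by $\|\cdot\|_2$.

The finite case rests on the next lemma. Combining (1.1) with modularity over matrix algebras is a familiar device in Hochschild cohomology (see [SS]). The point here is to apply (1.1) to a small corner of the map, where its norm is small.

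**Lemma 1.2.** *Let $M\subset N$ be von Neumann algebras and let $\tau$ be a faithful normal tracial state on $M$. Assume that $M$ contains matrix units $(e_{ij})_{i,j\le d}$ with $\sum e_{ii}=1$. Let $T\colon N\to L_2(\tau)$ be a normal linear map which is the identity on $M$, and suppose that*
$$\|eT(x)\|_2\le\varepsilon\|x\|,\qquad \|T(x)e\|_2\le\varepsilon\|x\|\tag{1.2}$$
*for all $x\in N$ and all projections $e\in M$ with $\tau(e)=1/d$. Then there are a linear map $\widetilde T\colon N\to L_2(\tau)$, which is the identity on $M$, and a positive $\psi\in N_*$ such that*
$$\|\widetilde Tx\|_2^2\le \varepsilon^2\|x\|^2+\min\{\psi(x^*x),\psi(xx^*)\}\qquad(x\in N).\tag{1.3}$$

The size of $\psi$ will not matter. We first explain how (1.3) is used. As in [Co] and [P3], we produce a hypertrace from the conjugation action on a standard Hilbert space.

**Lemma 1.3.** *In the situation of Lemma 1.2, assume that $\varepsilon<1/2$. Then there are a nonzero central projection $z\in M$ and a normal norm one projection from $zNz$ onto $zM$.*

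**Proof.** Let $u\in M$ be unitary and set $\psi_u(x)=\psi(uxu^*)$. For any projection $q\in N$, apply (1.3) to the two terms of $u=uq+u(1-q)$, using $x^*x$ for the first and $xx^*$ for the second. This gives
$$1=\|\widetilde Tu\|_2\le 2\varepsilon+\psi(q)^{1/2}+\psi_u(1-q)^{1/2}.$$
Hence $\psi(q)+\psi_u(1-q)\ge c$, where $c=(1-2\varepsilon)^2/2>0$. Take for $q$ the support of the negative part of $\psi-\psi_u$. Since $\psi(1)=\psi_u(1)$, we obtain
$$\|\psi-\psi_u\|\le 2\psi(1)-2c.\tag{1.4}$$

Let $(N,H,J,\mathcal P)$ be the standard form of $N$, and write $\omega_\xi$ for the vector functional of $\xi\in H$. By [H1, Lemma 2.10], we have $\psi=\omega_\xi$ for some $\xi\in\mathcal P$, and
$$\|\eta-\eta'\|^2\le\|\omega_\eta-\omega_{\eta'}\|\qquad(\eta,\eta'\in\mathcal P).$$
The operators $W(u)=uJuJ$ form a unitary representation of the unitary group of $M$. They preserve $\mathcal P$, and $\omega_{W(u^*)\xi}=\psi_u$. Thus (1.4) yields
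$$\langle W(u)\xi,\xi\rangle\ge c\qquad\text{for every unitary }u\in M.$$
Let $\eta$ be the vector of least norm in the closed convex hull of the orbit of $\xi$. It is fixed by $W$, and $\langle\eta,\xi\rangle\ge c$. So $\omega=\omega_\eta$ is a nonzero normal positive functional on $N$ with
$$\omega(ax)=\omega(xa)\qquad(a\in M,\ x\in N).$$

The support $z$ of $\omega|_M$ is central in $M$, and $\omega$ is a faithful trace on $zM$. For positive $x\in zNz$ and positive $a\in zM$ we have
$$0\le\omega(xa)=\omega(a^{1/2}xa^{1/2})\le\|x\|\,\omega(a).$$
By the Radon–Nikodym theorem for traces, there is a unique positive $E(x)\in zM$ with $\omega(E(x)a)=\omega(xa)$ for all $a\in zM$. The linear extension of $E$ is positive and fixes $zM$, so it has norm one. It is normal because $\omega$ is normal and the functionals $\omega(\,\cdot\,a)$ are dense in $(zM)_*$. ∎

**Corollary 1.4.** *Let $P$ be a normal projection from $N$ onto $M$, where $M$ is $\sigma$-finite and either of type $\mathrm{II}_1$ or abelian. Then the conclusion of Lemma 1.3 holds.*

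**Proof.** Fix a faithful normal tracial state on $M$ and an integer $d=2^k>4\|P\|^2$. If $M$ is of type $\mathrm{II}_1$, it contains a unital copy of $M_d$. The map $P$ satisfies (1.2) with $\varepsilon=\|P\|d^{-1/2}<1/2$, so Lemma 1.3 applies.

If $M$ is abelian, then $\|P\|_{cb}=\|P\|$, as for every bounded map with values in a commutative $C^*$-algebra [Pa, Chapter 3]. The same argument therefore applies to $P\otimes\mathrm{id}\colon M_d(N)\to M_d(M)$. We then restrict the resulting norm one projection to the upper left corner. ∎

**Proof of Lemma 1.2.** Let $G$ be the finite group of signed permutation matrices in $M_d=\mathrm{span}(e_{ij})$. Define
$$\widetilde T(x)=|G|^{-2}\sum_{u,v\in G}u^*T(uxv)v^*.$$
This map is normal, is the identity on $M$, and still satisfies (1.2). Since $G$ spans $M_d$, it is an $M_d$-bimodule map.

The map $S(x)=e_{11}\widetilde T(x)$ has norm at most $\varepsilon$. Let $f,g$ be normal functionals given by (1.1) for $S$. Since $S(e_{1j}x)=e_{1j}\widetilde T(x)$, we have
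$$\begin{aligned}\|\widetilde Tx\|_2^2=\sum_{j=1}^d\|S(e_{1j}x)\|_2^2&\le\varepsilon^2\sum_{j=1}^d\big(f(x^*e_{jj}x)+g(e_{1j}xx^*e_{j1})\big)\\&\le\varepsilon^2\|x\|^2+\varepsilon^2\sum_{j=1}^d g(e_{1j}xx^*e_{j1}).\end{aligned}$$
Similarly, apply (1.1) to $x\mapsto\widetilde T(x)e_{11}$ and evaluate at the elements $xe_{j1}$. We find a positive $f'\in N_*$ such that
$$\|\widetilde Tx\|_2^2\le\varepsilon^2\|x\|^2+\varepsilon^2\sum_{j=1}^d f'(e_{1j}x^*xe_{j1}).$$
Thus (1.3) holds with $\psi(y)=\varepsilon^2\sum_j(g+f')(e_{1j}ye_{j1})$. ∎

We turn to type III, where the difficulty is to keep normality while averaging. In the next two lemmas, $M\subset N\subset B(H)$ are von Neumann algebras and $M$ is $\sigma$-finite of type III. Thus every projection of $M$ is equivalent to its central support, and is the sum of two equivalent orthogonal projections. Moreover, $M$ contains isometries $(w_n)_{n\ge1}$ with mutually orthogonal ranges (see [KR, §6.3]).

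For a bounded map $T\colon N\to M$, put $T^\sharp(x)=T(x^*)^*$ and
$$\|T\|_r=\sup\Big\{\Big\|\sum T(x_i)T(x_i)^*\Big\|^{1/2}:\Big\|\sum x_ix_i^*\Big\|\le1\Big\},\qquad \|T\|_c=\|T^\sharp\|_r,$$
where the supremum runs over finite families in $N$. For an isometry $v\in M$, set
$$(\lambda_vT)(x)=v^*T(vx).$$
Let $\mathcal L(T)$ be the closure of $\{\lambda_vT: v\in M,\ v^*v=1\}$ for the topology of pointwise weak\* convergence. This set is compact, and it is invariant under the continuous maps $\lambda_v$, since $\lambda_v\lambda_w=\lambda_{wv}$. If $T$ is a projection onto $M$, or a right $M$-module map, then so is every element of $\mathcal L(T)$. For each central projection $z\in M$, the function $S\mapsto\|zS\|_r$ is lower semicontinuous and is not increased by any $\lambda_v$.

The use of a minimal invariant set in part (b) below is adapted from Christensen and Sinclair [CS1, CS2].

**Lemma 1.5.** *Let $T$ be a normal projection from $N$ onto $M$.*

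*(a) There is $T_0\in\mathcal L(T)$ such that every $S\in\mathcal L(T_0)$ is normal and satisfies $\|S\|_c\le\|T\|$.*

*(b) If $\|T\|_r<\infty$, then $\mathcal L(T_0)$ contains a left $M$-module map.*

**Proof.** (a) For $\zeta\in H$, apply (1.1) to $x\mapsto T(x)\zeta$. We get positive $f_\zeta,g_\zeta\in N_*$, of norm at most $\|T\|^2\|\zeta\|^2$, with $\|T(x)\zeta\|^2\le f_\zeta(x^*x)+g_\zeta(xx^*)$. Hence
$$\|(\lambda_{w_n}T)(x)\zeta\|^2\le f_\zeta(x^*x)+\|x\|^2g_\zeta(w_nw_n^*).$$
The last term tends to $0$, since $\sum w_nw_n^*\le1$. Let $T_0$ be a cluster point of $(\lambda_{w_n}T)$. Then $S=T_0$ satisfies
$$\|S(x)\zeta\|^2\le f_\zeta(x^*x)\qquad(x\in N,\ \zeta\in H).\tag{1.5}$$
This inequality is preserved by each $\lambda_v$ and by pointwise weak\* limits, so it holds throughout $\mathcal L(T_0)$. It gives $\|S\|_c\le\|T\|$. It also shows that each functional $x\mapsto\langle S(x)\zeta,\zeta'\rangle$ is $\sigma$-strongly continuous, so $S$ is normal.

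(b) By compactness and Zorn's lemma, $\mathcal L(T_0)$ contains a minimal nonempty closed set $\mathcal K$ invariant under all the $\lambda_v$. For a central projection $z$, the sublevel sets of $S\mapsto\|zS\|_r$ in $\mathcal K$ are closed and invariant. So this function is a finite constant on $\mathcal K$.

Fix $S\in\mathcal K$. We claim that for every projection $e\in M$,
$$(1-e)S(ex)=0\qquad(x\in N).\tag{1.6}$$
Assume first that $1-e$ has central support $1$. Suppose that $b=(1-e)S(ex)\ne0$ for some $x$ with $\|x\|\le1$. There are $\delta>0$ and a nonzero spectral projection $q\le1-e$ of $bb^*$ such that $qbb^*q\ge\delta q$. Let $z$ be the central support of $q$. The projection $q+(1-z)(1-e)$ has central support $1$, so it equals $vv^*$ for an isometry $v\in M$. Then $vv^*\le1-e$ and $zvv^*=q$, whence
$$z\,v^*S(ex)S(ex)^*v=v^*qbb^*qv\ge\delta z.\tag{1.7}$$

Put $r=\|zS\|_r$, and let $(y_i)$ be a finite family in $N$ with $\sum y_iy_i^*\le1$. Since
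$$\sum(vy_i)(vy_i)^*+(ex)(ex)^*\le vv^*+e\le1,$$
we have
$$z\sum S(vy_i)S(vy_i)^*+zS(ex)S(ex)^*\le r^2z.$$
Multiply by $v^*$ on the left and by $v$ on the right, and use (1.7). Taking the supremum over $(y_i)$, we get $\|z\lambda_vS\|_r^2\le r^2-\delta$. This contradicts the constancy of the function on $\mathcal K$.

For a general $e$, write $e=e_1+e_2$ with $e_1,e_2$ orthogonal and equivalent. Each $1-e_k$ has central support $1$, so $(1-e_k)S(e_kx)=0$. Multiplying by $1-e$ and adding gives (1.6).

Finally, (1.6) for $e$ and for $1-e$ gives $S(ex)=eS(x)$. The projections span a norm dense subspace of $M$, so $S$ is a left module map. ∎

**Lemma 1.6.** *If there is a normal $M$-bimodule projection $T$ from $N$ onto $M$, then there is a normal projection of norm one.*

**Proof.** Let $K$ be the image under $T$ of the closed unit ball of $N$. It is weak\* compact, and $aKb\subset K$ for all contractions $a,b\in M$. If $x_1,x_2$ are contractions in $N$ and $z$ is a central projection of $M$, then
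$$zT(x_1)+(1-z)T(x_2)=T\big(zx_1z+(1-z)x_2(1-z)\big)\in K.$$
So the positive central elements of $K$ form an upward directed, weak\* compact set. This set has a largest element $C$, and $C\ge1$.

We claim that $\|C^{-1}y\|\le1$ for all $y\in K$. Otherwise, put $h=C^{-1}|y|$ and choose $\delta>0$ such that $q=1_{[1+\delta,\infty)}(h)$ is nonzero. By polar decomposition, $|y|\in K$. Multiplying by the contraction $(1+\delta)h^{-1}q$, we get $(1+\delta)Cq\in K$. Let $z$ be the central support of $q$, and choose $v\in M$ with $v^*v=z$ and $vv^*=q$. Then
$$(1+\delta)Cz=v^*(1+\delta)Cq\,v\in K,$$
which contradicts the choice of $C$.

Now choose a contraction $s\in N$ with $T(s)=C$, and set $E(x)=C^{-1}T(xs)$. This map is normal, and it is contractive by the claim. For $a\in M$ we have $E(a)=C^{-1}aT(s)=a$. ∎

We state the passage to biduals in a form that will also serve in §2.

**Lemma 1.7.** *Let $A\subset B$ be $C^*$-algebras, and let $\pi\colon A\to M$ be a $*$-homomorphism with weak\* dense range in a von Neumann algebra $M$. There are a von Neumann algebra $\mathcal N\supset M$ and a completely positive contraction $j\colon B\to\mathcal N$ extending $\pi$, with the following property.*

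*Let $X$ be $M$, or $L_2(\tau)$ for a faithful normal tracial state $\tau$ on $M$, and let $T\colon B\to X$ be a bounded extension of $\pi$. Then there is a normal map $\widehat T\colon\mathcal N\to X$ which is the identity on $M$ and sends the unit ball of $\mathcal N$ into the weak\* closure of $\{T(b):\|b\|\le1\}$.*

**Proof.** The normal extension of $\pi$ to $A^{**}$ is surjective, and its kernel is $(1-z)A^{**}$ for a central projection $z\in A^{**}$. Use it to identify $M$ with $zA^{**}$, so that $\pi(a)=za$. View $A^{**}$ inside $B^{**}$, and put $\mathcal N=zB^{**}z$ and $j(b)=zbz$.

The map $T$ has a normal extension $B^{**}\to X$, which agrees on $A^{**}$ with that of $\pi$. Let $\widehat T$ be its restriction to $\mathcal N$. The assertion about unit balls follows from Goldstine's theorem. ∎

**Proof of Theorem 1.1.** (ii) Let $P$ be a normal projection onto $M$. Suppose first that $M$ is $\sigma$-finite of type III. Apply Lemma 1.5(a) to $P^\sharp$ and take $\sharp$ of the result. This gives a normal projection $P_1$ with $\|P_1\|_r<\infty$. Lemma 1.5 applied to $P_1$ gives a normal left module projection $P_2$ with $\|P_2\|_c<\infty$.

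Now $P_2^\sharp$ is a normal right module projection with $\|P_2^\sharp\|_r<\infty$. By Lemma 1.5 again, $\mathcal L(P_2^\sharp)$ contains a normal left module projection, and this is still a right module map. Lemma 1.6 completes this case.

In general, each nonzero central projection of $M$ dominates a nonzero projection $p$ such that $pMp$ is abelian, of type $\mathrm{II}_1$, or of type III. Replacing $p$ by the support of a normal state on $pMp$, we may assume that $pMp$ is $\sigma$-finite. The map $x\mapsto pP(x)p$ is a normal projection from $pNp$ onto $pMp$. By Corollary 1.4 or by the preceding case, there are a nonzero projection $p'\le p$ in $M$ and a normal norm one projection from $p'Np'$ onto $p'Mp'$. Lemma 0.1 now proves (ii).

(i) Apply Lemma 1.7 with $A=M$, $B=N$ and $\pi=\mathrm{id}$. The given projection yields a normal projection from $\mathcal N$ onto $M$. By (ii), there is a norm one projection $E\colon\mathcal N\to M$. Then $E\circ j$ is a norm one projection from $N$ onto $M$. ∎

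## §2. An extension theorem.

Let $\tau$ be a faithful normal tracial state on $M$, and let $L_p(\tau)$ be the associated non-commutative $L_p$-space. For a bounded map $T$ from a $C^*$-algebra to $L_2(\tau)$ and for $t>0$, put
$$\delta_T(t)=\sup\big\{\max(\|eT(x)\|_2,\|T(x)e\|_2)\big\},$$
where the supremum runs over all contractions $x$ and all projections $e\in M$ with $\tau(e)\le t$. We call $T$ *equi-integrable* if $\delta_T(t)\to0$ as $t\to0$.

**Theorem 2.1.** *Let $A\subset B$ be $C^*$-algebras, and let $\pi\colon A\to M$ be a $*$-homomorphism with weak\* dense range in a von Neumann algebra $M$. The following are equivalent.*

*(i) $\pi$ extends to a completely positive contraction $B\to M$.*

*(ii) $\pi$ extends to a bounded linear map $B\to M$.*

*If $M$ has a faithful normal tracial state $\tau$, they are also equivalent to each of the following.*

*(iii) For some $p>2$, $\pi$ extends to a bounded linear map $B\to L_p(\tau)$.*

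*(iv) $\pi$ extends to an equi-integrable bounded linear map $B\to L_2(\tau)$.*

**Remark.** The exponent in (iii) cannot be lowered to $2$. Extend $\tau\circ\pi$ to a state on $B$. Its GNS space contains $L_2(\tau)$, and the GNS map followed by the orthogonal projection onto $L_2(\tau)$ is a contractive extension of $\pi$. This works in particular when $A=M$ is not injective and $B=B(H)$, in which case (i) fails. We do not treat analogues of (iii) for non-tracial states.

Before proving the theorem, we give two consequences.

**Corollary 2.2.** *A von Neumann algebra $M\subset B(H)$ is injective if and only if it is complemented in $B(H)$. More generally, $M$ is injective whenever $\mathrm{id}_M=vu$, where $u\colon M\to B(K)$ is c.b. and $v\colon B(K)\to M$ is bounded.*

**Proof.** Only the last assertion needs an argument. By the factorization theorem for c.b. maps [Pa, Chapter 8], we can write $u(x)=V\sigma(x)W$, with $V,W$ bounded and $\sigma\colon M\to B(K')$ a $*$-representation. Since $u$ is one-to-one, $\sigma$ is faithful. The map $y\mapsto\sigma(v(VyW))$ is a bounded projection from $B(K')$ onto $\sigma(M)$. By Theorem 1.1(i) there is one of norm one, so $M\simeq\sigma(M)$ is injective. ∎

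**Corollary 2.3.** *A $C^*$-algebra $A\subset B(H)$ has the weak expectation property if and only if the inclusion $A\to A^{**}$ extends to a bounded linear map $B(H)\to A^{**}$.*

**Proof.** The weak expectation property is condition (i) of Theorem 2.1 for this inclusion. ∎

**Remark.** The hypotheses on $u$ and $v$ in Corollary 2.2 cannot be interchanged. Pisier [P6] showed that the identity of a free group factor factors through $B(K)$ with $u$ normal, unital and positive, and $v$ completely contractive.

Likewise, $M$ cannot be an arbitrary $C^*$-subalgebra in Theorem 1.1(i). The algebra $\{f\in C[0,1]:f(0)=f(1)\}$ has codimension one in $C[0,1]$. A conditional expectation $E$ onto it would satisfy $E(f)=f$ on $(0,1)$ by modularity, and so would be the identity.

**Proof of Theorem 2.1.** The implications (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii) are clear. The implication (iii) $\Rightarrow$ (iv) follows from Hölder's inequality, which bounds both $\|ey\|_2$ and $\|ye\|_2$ by $\tau(e)^{1/2-1/p}\|y\|_p$.

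Let $\mathcal N$ and $j$ be as in Lemma 1.7. To prove (i), it suffices to find a norm one projection $E\colon\mathcal N\to M$, for then $E\circ j$ is the required extension. If (ii) holds, such an $E$ exists by Lemma 1.7 and Theorem 1.1(ii).

Assume (iv), and let $T$ be the given extension. Lemma 1.7 provides a normal map $\widehat T\colon\mathcal N\to L_2(\tau)$ which is the identity on $M$. By weak lower semicontinuity of the norm, $\delta_{\widehat T}\le\delta_T$.

Let $z_1$ and $z_2=1-z_1$ be the central projections of the type I and type $\mathrm{II}_1$ parts of $M$. Since $z_1M$ is injective, there is a norm one projection $E_1\colon z_1\mathcal Nz_1\to z_1M$.

Let $z\le z_2$ be a nonzero central projection, and equip $zM$ with the tracial state $\tau(z)^{-1}\tau$. For $d=2^k$, the map $x\mapsto z\widehat T(x)$ on $z\mathcal Nz$ satisfies the hypotheses of Lemma 1.2 with
$$\varepsilon=\tau(z)^{-1/2}\,\delta_T(1/d).$$
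This is less than $1/2$ for large $k$, so Lemma 1.3 applies. As $z$ was arbitrary, Lemma 0.1 gives a norm one projection $E_2\colon z_2\mathcal Nz_2\to z_2M$. Then
$$E(x)=E_1(z_1xz_1)+E_2(z_2xz_2)$$
is a norm one projection from $\mathcal N$ onto $M$. ∎
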